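# Low-Rank Recovery via Deep Matrix Factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether gradient flow on a product of $N\ge3$ square matrices, started near the origin and run without a penalty, recovers a low-rank matrix from few linear measurements. Such guarantees have been available for two factors, or for commuting measurements. We prove them at every depth under a restricted isometry condition. For a $d\times d$ target with fixed, distinct nonzero singular values, $O(d)$ Gaussian measurements suffice, and the limit of the flow tends to the target as a random orthogonal initialization shrinks to zero. For positive semidefinite targets and identity initialization, all conditions are explicit and polynomial. In that case the path visits the least-squares estimators of rank $1,2,\dots,r$ in turn, and early stopping gives the minimax error rate under noise. Positive semidefinite targets with repeated eigenvalues are recovered to any polynomial accuracy from $d^{1+\beta}$ measurements, for every $\beta>0$. The proofs treat the flow as an inverse scale space. Their main tool is a differential inequality for Bregman distances of Ky Fan norms, taken to a moving target.

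## 1. Introduction

Let $M\in\mathbb R^{d\times d}$ be an unknown matrix of rank $r<d$, observed through
$$y=\mathcal A(M)+\varepsilon\in\mathbb R^m ,\tag{1.1}$$
where $\mathcal A$ is linear and $m\ll d^2$. Put $f(W)=\frac12\|y-\mathcal A(W)\|_2^2$. *Deep matrix factorization* runs gradient flow on $\mathcal L=f(W_N\cdots W_1)$:
$$\dot W_l=-\nabla_{W_l}\mathcal L,\qquad W_l(0)=\alpha O_l,\qquad l=1,\dots,N.\tag{1.2}$$
Here the $O_l$ are orthogonal $d\times d$ matrices and $\alpha>0$ is small. The algorithm is not told the rank. By [ACH18], the product $W=W_N\cdots W_1$ obeys the closed equation
$$\dot W=\mathcal P_W(G):=\sum_{q=0}^{N-1}(WW^\top)^{q/N}\,G\,(W^\top W)^{(N-1-q)/N},\qquad W(0)=\alpha^NO,\tag{1.3}$$
where $G=G(W)=\mathcal A^*(y-\mathcal A(W))$ and $O=O_N\cdots O_1$.

For two factors, small initialization is known to lead to $M$ under the restricted isometry property (RIP) [LMZ18, SS21, SSX23]. Arora, Cohen, Hu and Luo [ACHL19] observed that deeper products recover low-rank matrices at least as well, and proved a theorem for commuting measurement matrices. Li, Luo and Lyu [LLL21] proposed that the deep flow adds one rank at a time, and justified the early stage of this process. A recent survey [CMR26] presents the bias towards low rank at general depth as an expectation, supported by experiments with Gaussian measurements. To our knowledge, recovery from $m\ll d^2$ such measurements has not been proved for any $N\ge3$. We prove it here.

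### 1.1. Motivations and contributions

Our starting point is the Bregman inverse scale space (ISS), analyzed by Osher, Ruan, Xiong, Yao and Yin [ORXYY16]. In ISS, a dual variable integrates the negative gradient, and a coordinate enters the model when its dual variable reaches $\pm1$. They show that false coordinates cannot reach this threshold before a certain stopping time. A differential inequality for a Bregman distance then brings the path to the oracle estimator before that time.

Equation (1.3) contains the same mechanism. Take $d=1$, $\mathcal A$ the identity and $y=\lambda>0$, so that $\dot w=Nw^{2-2/N}(\lambda-w)$. In the variables
$$s=(N-2)\alpha^{N-2}t,\qquad \rho=1-(\alpha^N/w)^{1-2/N},\tag{1.4}$$
this reads $d\rho/ds=\lambda-w$. As $\alpha\to0$, the relation between $w$ and $\rho$ becomes "$\rho\le1$, and $w=0$ unless $\rho=1$". This is ISS, and $w$ jumps from $0$ to $\lambda$ at $s=1/\lambda$.

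For matrices, every singular value has such a dual variable. The difficulty lies in the singular vectors. Those already learned rotate about $\alpha^{2-N}$ times faster than the dual variables move, and they drag the unlearned ones along. A pointwise bound on the measurement error therefore gets multiplied by a time of order $\alpha^{2-N}$.

We avoid this by taking the Bregman distance to the *moving target*
$$T=T(W)=W+G(W),$$
which is close to $M$. The measurement error then enters only through the total variation of $T$. This is at most the RIP constant times the length of the path, so it remains to bound that length. We obtain three results.

1. For a positive semidefinite target with distinct nonzero eigenvalues, the flow from a small identity follows an ISS path through the rank-constrained least-squares estimators (Theorem 3.1).
2. For an arbitrary target with distinct nonzero singular values, recovery holds from a small random orthogonal initialization (Theorem 4.1).
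3. For positive semidefinite targets, distinctness can be dropped if the RIP constant is at most a multiple of $\alpha^\beta$, with $\beta>0$ arbitrary (Theorem 4.2).

In the first two cases, without noise, $\lim_{\alpha\to0}\lim_{t\to\infty}W(t)=M$.

### 1.2. Notation and assumptions

Throughout, $N\ge3$. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The Ky Fan norm $\|\cdot\|_{(j)}$ is the sum of the $j$ largest singular values. We normalize
$$M=U\operatorname{diag}(\lambda_1,\dots,\lambda_r)V^\top,\qquad 1=\lambda_1\ge\dots\ge\lambda_r>0=\lambda_{r+1},$$
where $U,V$ have orthonormal columns.

Let $W=\sum_i\sigma_iu_iv_i^\top$ be a singular value decomposition, with $\sigma_1\ge\dots\ge\sigma_d$. Entries are taken in these moving bases, so $T_{il}=u_i^\top Tv_l$. The block with $i,l>j$ is denoted by $T_{>j}$. Note that $G_{il}=T_{il}$ for $i\ne l$. A dot is a derivative in $t$, and $s$ is the slow time (1.4). Differential inequalities hold almost everywhere.

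Let $\delta$ be the least number such that
$$\big|\|\mathcal A(Z)\|_2^2-\|Z\|_F^2\big|\le\delta\|Z\|_F^2\qquad\text{whenever }\operatorname{rank}Z\le2r+1 .$$
Put $\mathcal E=\mathcal A^*\mathcal A-I$ and $\Xi=\mathcal A^*\varepsilon$. Then
$$T=M+\mathcal E(M-W)+\Xi,\qquad \dot T=-\mathcal E\dot W .$$
By polarization, $|\langle\mathcal EZ,Z'\rangle|\le\delta\|Z\|_F\|Z'\|_F$ when the two ranks sum to at most $2r+1$. Splitting an arbitrary $Z$ into rank-one terms gives
$$|\langle\mathcal EZ,Z'\rangle|\le\delta\|Z\|_*\|Z'\|_F\quad(\operatorname{rank}Z'\le2r),\qquad\|\mathcal EZ\|\le\delta\|Z\|_* .\tag{1.5}$$

We write $\widehat W_j$ for any minimizer of $f$ over matrices of rank at most $j$. The *oracle estimator* is $\widehat W_r$. Unless stated otherwise, $c$ and $C$ are absolute constants. The constant $c_0>0$ is absolute and sufficiently small.

### 1.3. Outline

Section 2 records basic properties of the path. Section 3 states the consistency theorem, and Section 4 its two generalizations. Section 5 develops the potential and its differential inequality. Section 6 discusses related work and Section 7 concludes. All proofs are in Appendix A.

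## 2. Solution paths of deep matrix factorization

The first lemma collects facts from [ACH18, ACHL19].

**Lemma 2.1 (Dual variables).** *The solution of (1.2) exists for all $t\ge0$ and is analytic, and $W(t)$ is invertible. Moreover, $u_i^\top\dot Wv_l=K_{il}G_{il}$, where*
$$\max(\sigma_i,\sigma_l)^{2-2/N}\le K_{il}\le N\max(\sigma_i,\sigma_l)^{2-2/N}.\tag{2.1}$$
*The dual variables $\rho_i=1-(\alpha^N/\sigma_i)^{1-2/N}<1$ start at $0$. For a suitable choice of singular vectors,*
$$\dot\sigma_i=N\sigma_i^{2-2/N}G_{ii},\qquad \frac{d\rho_i}{ds}=G_{ii}=T_{ii}-\sigma_i .\tag{2.2}$$

The moving target stays close to $M$ as long as the path has no false positives.

**Lemma 2.2.** *Let $Nr\delta+r\|\Xi\|\le\eta\le1/100$. If $\sigma_{r+1}\le1/d$ on $[0,t_1]$, then on this interval*
$$\|W\|\le2,\qquad\|T-M\|\le2\eta,\qquad\|G\|\le4 .$$

## 3. Consistency of the dynamics

### 3.1. Assumptions

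The conditions involve two positive parameters, $\gamma$ and $\eta$.

- **(A1) Separation:** $\lambda_j-\lambda_{j+1}\ge\gamma$ for $1\le j\le r$.
- **(A2) Restricted isometry and signal strength:** $Nr\delta+r\|\Xi\|\le\eta\le c_0\gamma$.
- **(A3) Small initialization:** $\alpha^N\le(\eta/(Nd))^{20}$.

A separation condition like (A1) is also used to describe the whole path at depth two [JLLDL23]. The exponent in (A3) is not optimized.

Some relation between $O$ and $M$ is needed. If $\mathcal A$ is the identity, $O=I$ and $M=-e_1e_1^\top$, then the noiseless path stays positive definite forever. In this section we assume that $O^\top M$ is symmetric positive semidefinite, written $O^\top M\succeq0$. This covers the standard case $M\succeq0$, $W_l(0)=\alpha I$.

### 3.2. Rank consistency and error bounds

Define the stopping time and the plateaus, in slow time, by
$$\bar s=\frac1{12\eta},\qquad I_j=\Big[\frac1{\lambda_j-10\eta},\ \frac1{\lambda_{j+1}+12\eta}\Big],\quad1\le j\le r .$$

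**Theorem 3.1 (Consistency at every depth).** *Assume (A1)–(A3) and $O^\top M\succeq0$. Then the following hold.*

- **A. (No false positives.)** *For all $s\le\bar s$, we have $\sigma_{r+1}\le8\alpha^N$.*
- **B. (One rank at a time.)** *For $1\le j\le r$ and $s\in I_j$, we have $\|W-\widehat W_j\|_F\le C\eta^{-4}d\alpha^N$.*
- **C. (Oracle estimator.)** *For $s\in I_r$,*
$$\|W-\widehat W_r\|_F\le Cd\alpha^N,\qquad\|W-M\|_F\le3\sqrt r\,\|\Xi\|+Cd\alpha^N .$$

Call $\mathcal A$ *Gaussian* if its measurement matrices have independent $\mathcal N(0,1/m)$ entries. For such an operator with $m\ge Crd$, and independent noise $\varepsilon\sim\mathcal N(0,\varsigma^2I)$, the standard covering argument gives
$$\delta\le C\sqrt{rd/m},\qquad\|\Xi\|\le C\varsigma\sqrt d$$
with probability at least $1-Ce^{-cd}$ [CP11]. Taking $\eta=c_0\gamma$ yields the following.

**Corollary 3.2 (Minimax error rate).** *Assume (A1), $O^\top M\succeq0$, and (A3) with $\eta=c_0\gamma$. Let $\mathcal A$ be Gaussian, with*
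$$m\ge CN^2r^3\gamma^{-2}d,\qquad\varsigma\le c\gamma/(r\sqrt d).$$
*With probability at least $1-Ce^{-cd}$, for all $s\in I_r$,*
$$\|W-M\|_F\le C\varsigma\sqrt{rd}+Cd\alpha^N .$$

The first term is the minimax rate over matrices of rank $r$ [CP11]. Without noise, no stopping is needed.

**Corollary 3.3 (Vanishing initialization).** *Assume (A1), (A2), $O^\top M\succeq0$ and $\varepsilon=0$. For all small $\alpha$ the flow converges, and*
$$\lim_{\alpha\to0}\ \lim_{t\to\infty}W(t)=M .$$

**Remark 3.4.** Suppose that $M\succeq0$, that $O=I$, and that the measurement matrices are symmetric, as in [LMZ18, ACHL19]. Then $W(t)$ is symmetric. Appending the antisymmetric part of the argument as further noiseless measurements leaves the path unchanged. The results therefore hold with $\delta$ replaced by the RIP constant on symmetric matrices of rank at most $4r+2$.

## 4. Generalizations to random initialization and repeated singular values

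### 4.1. Arbitrary targets

A random orthogonal initialization is nearly orthogonal to the target, and this also suffices.

**Theorem 4.1 (Uninformed initialization).** *For every $N\ge3$ and $\gamma\in(0,1]$ there is $\eta_0=\eta_0(N,\gamma)>0$ with the following property. Assume (A1)–(A3) with some $\eta\le\eta_0$, and assume $\|U^\top OV\|\le\eta$. Then, for $s\in[3/\lambda_r,4/\lambda_r]$,*
$$\|W-\widehat W_r\|_F\le C_Nd\alpha^N,\qquad\|W-M\|_F\le3\sqrt r\,\|\Xi\|+C_Nd\alpha^N ,$$
*where $C_N$ depends only on $N$. If $\varepsilon=0$, the conclusion of Corollary 3.3 also holds.*

If the $O_l$ are independent and Haar distributed, each entry of $U^\top OV$ is distributed as a coordinate of a uniform unit vector. Hence
$$\mathbb P(\|U^\top OV\|>\eta_0)\le2r^2e^{-d\eta_0^2/(2r^2)} .$$
Also, (A1) forces $r\le1/\gamma$. So any target satisfying (A1) is recovered from $m\ge C(N,\gamma)\,d$ noiseless Gaussian measurements, with failure probability exponentially small in $d$. The constant $\eta_0$ comes from a compactness argument and is not explicit.

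### 4.2. Repeated eigenvalues

**Theorem 4.2 (No separation).** *Fix $N\ge3$, $r\ge1$ and $\lambda,\beta\in(0,1]$. There are $c_1,C_1>0$, depending only on these, with the following property. Assume $\varepsilon=0$, $O^\top M\succeq0$, $\lambda_r\ge\lambda$, and*
$$\alpha\le c_1d^{-1/2},\qquad\delta\le c_1\alpha^\beta .$$
*Then $\|W-M\|_F\le C_1d\alpha^N$ for $s\in[3/\lambda_r,4/\lambda_r]$.*

Take $\alpha=d^{-a}$ with $a\ge1$. Then $O(d^{1+2a\beta})$ Gaussian measurements give error $O(d^{1-aN})$. Here $a$ may be chosen first, and $\beta$ as small as desired.

## 5. Analysis of the dynamics

In this section we assume (A2), with $\gamma\le1$. All times lie in an interval $[0,t_1]$ on which $\sigma_{r+1}\le1/d$, so Lemma 2.2 applies. We write $\omega=\|\dot W\|_*$ for the speed of the path.

### 5.1. Potential function

If $\sigma_j>\sigma_{j+1}$, the gradient of $\|\cdot\|_{(j)}$ at $W$ is $\sum_{i\le j}u_iv_i^\top$. The Bregman distance of this norm between $T$ and $W$ is therefore
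$$D_j=\|T\|_{(j)}-\sum_{i\le j}T_{ii}\ \ge0 .$$
It plays the role of the $\ell_1$ Bregman distance in [ORXYY16]. We put $\theta_j=\sqrt{D_j/\gamma}$ and $D_0=0$.

For a matrix $Z$, let $\widetilde Z=\begin{pmatrix}0&Z\\Z^\top&0\end{pmatrix}$. The eigenvalues of $\widetilde W$ are $\pm\sigma_i$, with eigenvectors $(u_i,\pm v_i)/\sqrt2$. Let $P_j$ project onto its $j$ leading eigenvectors, and put
$$b_j=\|(I-P_j)\widetilde TP_j\|_F .$$

**Lemma 5.1.** *Let $j\le r$ satisfy $\lambda_j-\lambda_{j+1}\ge\gamma$. On any interval where $\sigma_j>\sigma_{j+1}$ and $\theta_j\le1/4$, the following hold.*

*(a) $\gamma\theta_j/2\le b_j\le5\theta_j$.*

*(b) $T_{ii}\ge\lambda_j-2\eta-D_j$ for $i\le j$, and $\|T_{>j}\|\le\lambda_{j+1}+2\eta+D_j$.*

*(c) There is $Q_j\ge0$ such that $\frac d{dt}\sum_{i\le j}T_{ii}=Q_j+\sum_{i\le j}u_i^\top\dot Tv_i$ and*
$$\dot\theta_j\le-Q_j-\tfrac18\sigma_j^{1-2/N}b_j+2\delta\omega/\gamma .\tag{5.1}$$

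*(d) The inequality $\sigma_j>\sigma_{j+1}$ also holds at the right endpoint of the interval.*

### 5.2. Differential inequality with exponential decay of the potential

By (5.1), $\theta_j$ can grow only in proportion to the length of the path. Under (A1), the negative terms in (5.1) control that length. Define
$$\Psi_j=\sum_{i\le j}\big(|G_{ii}|+32N\theta_i\big),\qquad\omega_j=\sum_{i\le j}\big(|\dot\sigma_i|+4N\sigma_i^{1-2/N}b_i\big),\qquad E_j=4Nd\,\sigma_{j+1}^{2-2/N}.$$

**Lemma 5.2 (Differential inequality).** *Assume (A1), and let $j\le r$. On any interval where $\sigma_1>\dots>\sigma_{j+1}$ and $\theta_1,\dots,\theta_j\le1/4$,*
$$\dot\Psi_j\le-\tfrac12\omega_j+\tfrac12E_j,\qquad\omega\le\omega_j+E_j,\qquad\|G-G_{>j}\|_F\le\Psi_j .$$

**Lemma 5.3 (Confinement and decay).** *Assume (A1), and let $j\le r$. Suppose that at time $t_0$ we have $\sigma_1>\dots>\sigma_{j+1}$ and $\theta_1,\dots,\theta_j\le\vartheta\le1/8$. Suppose also that $\int_{t_0}^{t_1}E_j\,dt\le1$. Then the strict ordering persists on $[t_0,t_1]$, and for $i\le j$,*
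$$\theta_i(t)+\frac18\int_{t_0}^t\sigma_i^{1-2/N}b_i\le\vartheta+34\eta/\gamma .\tag{5.2}$$
*If moreover $\sigma_j\ge\lambda_j/2$ on $[t',t]\subset[t_0,t_1]$, then*
$$\Psi_j(t)\le12Nr\,e^{-\gamma^2(t-t')/64}+32\gamma^{-2}\max_{[t',t]}E_j .\tag{5.3}$$

### 5.3. From the potential to the error bound

The next lemma converts a small potential into closeness to a least-squares estimator. The one after it supplies the initial condition for Lemma 5.3.

**Lemma 5.4.** *Let $j\le r$, and let $\nu\in(0,1)$ satisfy $\nu\ge2\delta$. If $\|G_{>j}\|\le(1-\nu)\sigma_j$, then*
$$\|W-\widehat W_j\|_F\le C\nu^{-1}\big(\|G-G_{>j}\|_F+d\sigma_{j+1}\big).$$

**Lemma 5.5.** *Let $O^\top M\succeq0$, and let $j\le r$ satisfy $\lambda_j-\lambda_{j+1}\ge\gamma$. For all sufficiently small $t>0$, we have $\sigma_j>\sigma_{j+1}$ and $D_j\le3\eta$.*

These lemmas give Theorem 3.1. For Theorem 4.1, we show that each $\theta_j$ becomes small just before the $j$-th singular value enters. For Theorem 4.2, only $\theta_r$ is available, and we bound the length of the path by a quantitative Sard theorem.

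## 6. Related work

**Two factors.** Gunasekar et al. [GWBNS17] raised the question of implicit regularization in matrix factorization and treated commuting measurements. Recovery under RIP is due to Li, Ma and Zhang [LMZ18]. It was extended to random initialization in [SS21] and to asymmetric factors in [SSX23]. The closest analogue of Theorem 3.1B is the depth-two theorem of Jin, Li, Lyu, Du and Lee [JLLDL23]. The recent recovery guarantee for label noise in [SS26] also concerns two factors, and greater depth is studied there by experiment.

**Three or more factors.** We use equation (1.3) from [ACH18] and the singular value equation from [ACHL19]. The latter paper also derives the motion of the singular vectors. Fully observed targets, for which the modes decouple, are analyzed in [SMG14, CGMR24]. Theorem 3.1B confirms, under its assumptions, all stages of the greedy picture proposed in [LLL21].

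**Borrowed ideas.** The ISS picture comes from [ORXYY16]: dual variables and absence of false positives up to a stopping time. That paper also uses a differential inequality for a Bregman distance. For diagonal networks, piecewise constant limits of ISS type were obtained by Berthier [B23] and by Pesme and Flammarion [PF23]. When $T$ is constant, the monotonicity of $D_j$ is a weighted form of the monotonicity in Brockett's double bracket flow [Br91]. The moving frames in Appendix A.4 are Kato's [Ka50]. Bounding the length of a gradient path by integrating over the values of the loss follows Łojasiewicz [L63] and Kurdyka [Ku98]. The estimate for near-critical values is Yomdin's [Y83].

## 7. Conclusion and future directions

At every depth $N\ge3$, gradient flow from a small orthogonal initialization recovers low-rank matrices under RIP. For a fixed spectrum with distinct nonzero singular values, the number of measurements is linear in $d$, which is the optimal order.

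Several questions remain open.

- We do not expect the dependence on $r$, $\gamma$ and $N$ to be optimal.
- Repeated singular values are treated only when $O^\top M\succeq0$, and with an RIP constant that depends mildly on $\alpha$.
- Finite step sizes and unbalanced initializations are not covered.

## Appendix A. Proofs

### A.1. Proofs for Section 2

*Proof of Lemma 2.1.* The squared speed of the flow (1.2) integrates to at most $\mathcal L(0)$, so there is no blow-up in finite time. The vector field is polynomial, so the solution is analytic. The balance relations $W_{l+1}^\top W_{l+1}=W_lW_l^\top$ are conserved, and they give (1.3) [ACH18, Theorem 1].

Reading (1.3) in the singular bases gives
$$K_{il}=\sum_{q=0}^{N-1}\sigma_i^{2q/N}\sigma_l^{2(N-1-q)/N},$$
and hence (2.1). An analytic singular value decomposition gives the equation for $\dot\sigma_i$ [ACHL19, Theorem 3]. The order of its branches changes only on a discrete set of times. The equation for $\rho_i$ follows by the chain rule. It shows that $\rho_i$ is bounded below on bounded intervals, so $\sigma_i>0$. ∎

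*Proof of Lemma 2.2.* While $\sigma_1\le2$, we have $\|M-W\|_*\le3r+1\le4r$. By (1.5), $\|T-M\|\le4r\delta+\|\Xi\|\le2\eta$. By (2.2), $\sigma_1$ decreases whenever it exceeds $1+2\eta$, so it never reaches $2$. Finally, $\|G\|\le\|T\|+\|W\|\le4$. ∎

### A.2. Proofs for Section 5

**Lemma A.1.** *Let $S$ be symmetric, with eigenvalues $\mu_1\ge\mu_2\ge\cdots$ and $g=\mu_j-\mu_{j+1}>0$. Let $\Pi$ project onto its $j$ leading eigenvectors. For an orthogonal projector $P$ of rank $j$, put $D=\langle S,\Pi-P\rangle$ and $b=\|P^\perp SP\|_F$. Then:*

*(i) $g\|\Pi-P\|_F^2\le2D$.*

*(ii) The compression of $S$ to the range of $P$ is at least $\mu_j-D$. Its compression to the range of $P^\perp$ is at most $\mu_{j+1}+D$.*

*(iii) If $D\le g/4$, then $D\le2b^2/g$.*

*Proof.* We have $\operatorname{tr}(\Pi P^\perp)=\operatorname{tr}(\Pi^\perp P)=\frac12\|\Pi-P\|_F^2$, and
$$D=\operatorname{tr}(S\Pi P^\perp)-\operatorname{tr}(S\Pi^\perp P)\ge(\mu_j-\mu_{j+1})\operatorname{tr}(\Pi P^\perp).$$
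This is (i).

By interlacing, the eigenvalues of the first compression are at most $\mu_1,\dots,\mu_j$ respectively. The deficits sum to $D$, so each is at most $D$. The same argument applied to $-S$ and $P^\perp$ completes (ii).

For (iii), let $S_0=PSP+P^\perp SP^\perp$ and $x=\|\Pi-P\|_F$. By (ii), $P$ is the leading projector of $S_0$, with gap at least $g/2$. Applying (i) to $S_0$ gives
$$D=\langle S-S_0,\Pi-P\rangle-\langle S_0,P-\Pi\rangle\le\sqrt2\,bx-gx^2/4\le2b^2/g .\qquad∎$$

*Proof of Lemma 5.1.* Apply Lemma A.1 with $S=\widetilde T$ and $P=P_j$. Then $D=D_j$ and $b=b_j$. Also $g\ge\gamma-4\eta\ge\gamma/2$ and $D_j\le\gamma/16\le g/4$.

Part (ii) gives (b). Part (iii) gives $\gamma\theta_j\le2b_j$. Part (i) gives $\|\Pi-P_j\|_F\le2\theta_j$. Since $\Pi^\perp\widetilde T\Pi=0$, we get $b_j\le2\|T\|\,\|\Pi-P_j\|_F\le5\theta_j$. This proves (a).

For (c), let $z_1\ge\dots\ge z_{2d}$ be the eigenvalues of $\widetilde W$, and work in its eigenbasis. Equation (1.3) becomes
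$$\frac d{dt}\widetilde W=\sum_{q=0}^{N-1}|\widetilde W|^{2q/N}\,\widetilde G\,|\widetilde W|^{2(N-1-q)/N}.$$
The off-diagonal entries of the right side are $\widetilde K_{il}\widetilde T_{il}$, where $\widetilde K_{il}\ge\max(|z_i|,|z_l|)^{2-2/N}$. The formula for the derivative of a spectral projector gives
$$Q_j:=\langle\widetilde T,\dot P_j\rangle=2\sum_{i\le j<l}\frac{\widetilde K_{il}}{z_i-z_l}\,\widetilde T_{il}^2\ \ge\ \sigma_j^{1-2/N}b_j^2 .\tag{A.1}$$
Here we used $z_i-z_l\le2\max(|z_i|,|z_l|)$ and $z_i\ge\sigma_j$. Since $\sum_{i\le j}T_{ii}=\langle\widetilde T,P_j\rangle$, the identity in (c) follows, and
$$\dot D_j=-Q_j+\Big\langle\frac d{dt}\widetilde T,\ \Pi-P_j\Big\rangle .$$

The upper right block of $\Pi-P_j$ has rank at most $2r$ and Frobenius norm at most $\sqrt2\,\theta_j$. By (1.5), the last inner product is at most $3\delta\omega\theta_j$. So wherever $\theta_j>0$,
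$$\dot\theta_j\le-\frac{Q_j}{2\gamma\theta_j}+\frac{2\delta\omega}\gamma .$$
One half of $Q_j/(2\gamma\theta_j)$ is at least $Q_j$, since $4\gamma\theta_j\le1$. The other half is at least $\sigma_j^{1-2/N}b_j/8$, by (A.1) and (a). This gives (5.1) where $\theta_j>0$.

The function $D_j$ is analytic and nonnegative, so $\theta_j$ is locally Lipschitz. Either its zeros are isolated, or it vanishes identically, in which case $Q_j=b_j=0$. Thus (5.1) holds almost everywhere.

For (d), part (b) and (2.2) give
$$\frac d{ds}(\rho_j-\rho_{j+1})\ge\gamma/2-(\sigma_j-\sigma_{j+1}).$$
So $\rho_j-\rho_{j+1}$ increases whenever the two singular values are within $\gamma/2$ of each other. They therefore cannot meet. ∎

*Proof of Lemma 5.2.* For $l>i$, the entries of $\widetilde T$ between $(u_i,v_i)/\sqrt2$ and $(u_l,\pm v_l)/\sqrt2$ are $(T_{li}\pm T_{il})/2$. Hence
$$\sum_{l>i}(T_{il}^2+T_{li}^2)\le2b_i^2 .\tag{A.2}$$
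It follows that $\|G-G_{>j}\|_F\le\sum_{i\le j}(|G_{ii}|+\sqrt2\,b_i)\le\Psi_j$.

Next split $\dot W$, in the singular bases, into three kinds of pieces.

- The diagonal entry $(i,i)$, for $i\le j$, has size $|\dot\sigma_i|$.
- For $i\le j$, the entries $(i,l)$ and $(l,i)$ with $l>i$ form one row and one column. By (2.1) and (A.2), their nuclear norm is at most $2N\sigma_i^{2-2/N}b_i\le4N\sigma_i^{1-2/N}b_i$.
- By (1.3), the remaining block has nuclear norm at most $N\sigma_{j+1}^{2-2/N}\|G\|_*\le E_j$.

Summing gives $\omega\le\omega_j+E_j$.

By Lemma 5.1(c), $\frac d{dt}T_{ii}=u_i^\top\dot Tv_i+Q_i-Q_{i-1}$, with $Q_0=0$. Since $\dot\sigma_i$ has the sign of $G_{ii}=T_{ii}-\sigma_i$,
$$\frac d{dt}|G_{ii}|\le-|\dot\sigma_i|+\delta\omega+Q_i+Q_{i-1}.$$
Add $32N$ times (5.1) for the index $i$, and sum over $i\le j$. The terms $Q_i$ are absorbed, and
$$\dot\Psi_j\le-\omega_j+65(\eta/\gamma)\,\omega\le-\omega_j+\tfrac12(\omega_j+E_j).\qquad∎$$

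*Proof of Lemma 5.3.* Consider the maximal interval starting at $t_0$ on which the hypotheses of Lemma 5.2 hold. Since $\Psi_j(t_0)\le8Nr$, that lemma gives
$$\int\omega\,dt\le2\Psi_j(t_0)+2\int E_j\,dt\le17Nr .$$
Integrating (5.1) gives (5.2). Its right side is less than $1/4$, and Lemma 5.1(d) excludes a collision of singular values. So the interval is all of $[t_0,t_1]$.

If $\sigma_j\ge\lambda_j/2\ge\gamma/2$, then for $i\le j$,
$$|\dot\sigma_i|\ge\gamma^2|G_{ii}|/4,\qquad4N\sigma_i^{1-2/N}b_i\ge N\gamma^2\theta_i .$$
Thus $\omega_j\ge\gamma^2\Psi_j/32$, and $\dot\Psi_j\le-\gamma^2\Psi_j/64+E_j/2$. Since $\Psi_j\le12Nr$ throughout, (5.3) follows. ∎

*Proof of Lemma 5.4.* Let $Y=\sum_{i\le j}\sigma_iu_iv_i^\top$ and $H=\widehat W_j-Y$, so that $\operatorname{rank}H\le2r$. Put $B=G_{>j}/(1-\nu)$. Since $\|B\|\le\sigma_j$, the matrix $Y$ is a best rank-$j$ approximation of $Y+B$. Hence $\|B\|_F\le\|H-B\|_F$, which means
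$$\langle G_{>j},H\rangle\le\tfrac12(1-\nu)\|H\|_F^2 .$$
Now $f(\widehat W_j)\le f(Y)$ and $G(Y)=G+\mathcal A^*\mathcal A(W-Y)$. Using (1.5),
$$\tfrac12(1-\delta)\|H\|_F^2\le\langle G(Y),H\rangle\le\big(\|G-G_{>j}\|_F+2d\sigma_{j+1}\big)\|H\|_F+\tfrac12(1-\nu)\|H\|_F^2 .$$
Solve for $\|H\|_F$, and add $\|W-Y\|_F\le d\sigma_{j+1}$. ∎

*Proof of Lemma 5.5.* Let $S$ be the symmetric part of $O^\top T$ at $t=0$. By (1.3),
$$W^\top W=\alpha^{2N}I+2N\alpha^{3N-2}\,t\,(S-\alpha^NI)+o(t)\qquad(t\downarrow0).$$
Since $\|S-O^\top M\|\le2\eta$, the spectrum of $S$ has a gap after its $j$-th eigenvalue. So $\sigma_j>\sigma_{j+1}$ for small $t>0$, and $\operatorname{span}(v_1,\dots,v_j)$ tends to the leading eigenspace of $S$. Also $u_i-Ov_i\to0$.

Thus $\sum_{i\le j}T_{ii}$ tends to the sum of the $j$ largest eigenvalues of $S$. Both this sum and $\|T\|_{(j)}$, at $t=0$, differ from $\lambda_1+\dots+\lambda_j$ by at most
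$$\|T-M\|_{(j)}\le\delta\sqrt j\,\big(\|M\|_F+d\alpha^N\big)+j\|\Xi\|\le2r\delta+r\|\Xi\|\le\eta .$$
Hence $\lim_{t\downarrow0}D_j\le2\eta$. ∎

### A.3. Proof of consistency

*Proof of Theorem 3.1.*

**Part A.** Let $t_1$ be the first time at which $s=\bar s$ or $\rho_{r+1}=1/2$. Up to $t_1$ we have $\sigma_{r+1}\le8\alpha^N\le1/d$, and
$$\int_0^{t_1}E_r\,dt\le\frac{256Nd\,\alpha^{2N-2}}{12\eta(N-2)\alpha^{N-2}}\le\frac{64d\alpha^N}\eta\le1 .$$
By Lemma 5.5, we may apply Lemma 5.3 with $j=r$, $\vartheta=\sqrt{3\eta/\gamma}$ and any sufficiently small $t_0>0$. It gives $\theta_i\le2\sqrt{\eta/\gamma}$, that is, $D_i\le4\eta$ on $(0,t_1]$ for $i\le r$.

Since $T_{ii}=\sigma_i(T)-D_i+D_{i-1}$, Lemmas 2.2 and 5.1(b) give
$$|T_{ii}-\lambda_i|\le6\eta,\qquad\|T_{>i}\|\le\lambda_{i+1}+6\eta\qquad(1\le i\le r).\tag{A.3}$$
By (2.2), $\rho_{r+1}\le6\eta s$, which is less than $1/2$ for $s<\bar s$. So $t_1$ corresponds to $\bar s$.

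**Part B.** Let $s\le1/(\lambda_{j+1}+12\eta)$. By (A.3), $\rho_{j+1}\le(\lambda_{j+1}+6\eta)s\le1-\eta$. Hence $\sigma_{j+1}\le\eta^{-3}\alpha^N$. Since $2-2/N\ge4/3$, (A3) gives
$$32\gamma^{-2}E_j\le128\gamma^{-2}Nd\,\eta^{-4}\alpha^{4N/3}\le\alpha^N .$$

While $\sigma_j<\eta$, we have $d\rho_j/ds\ge\lambda_j-7\eta$. As $\rho_j<1$, the value $\sigma_j$ reaches $\eta$ by the slow time $1/(\lambda_j-7\eta)$. While $\sigma_j\le\lambda_j/2$, we also have $\dot\sigma_j\ge\gamma\sigma_j^2$. So $\sigma_j$ reaches $\lambda_j/2$ within a further $\eta^{-2}$ units of $t$, and it does not fall below this value again.

The slow times $1/(\lambda_j-7\eta)$ and $1/(\lambda_j-10\eta)$ differ by at least $3\eta$. By (A3), the corresponding difference in $t$ is at least
$$3\eta\,\alpha^{-N/3}/N\ \ge\ \eta^{-2}+64\gamma^{-2}\log(12Nr/\alpha^N).$$
The hypotheses of Lemma 5.2 hold on $(0,t_1]$ by Part A, so the derivation of (5.3) applies to the index $j$. It gives $\Psi_j\le2\alpha^N$ on $I_j$.

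On $I_j$ we now have $\sigma_j\ge\lambda_j-7\eta$ and $\|G_{>j}\|\le\lambda_{j+1}+7\eta$. Lemma 5.4 with $\nu=\gamma/2$ proves Part B.

**Part C.** For $j=r$ we may take $\nu=1/2$ and use $\sigma_{r+1}\le8\alpha^N$. This gives the first bound. For $H=\widehat W_r-M$, the inequality $f(\widehat W_r)\le f(M)$ gives
$$\tfrac12(1-\delta)\|H\|_F^2\le\langle\Xi,H\rangle\le\sqrt{2r}\,\|\Xi\|\,\|H\|_F .$$
Therefore
$$\|\widehat W_r-M\|_F\le3\sqrt r\,\|\Xi\|,\tag{A.4}$$
and the second bound follows. ∎

*Proof of Corollary 3.3.* A balanced tuple satisfies $\|W_l\|=\|W\|^{1/N}$ for every $l$. So the set $\mathcal K$ of balanced tuples with product $M$ is compact. Moreover, balanced tuples whose products tend to $M$ approach $\mathcal K$. By Theorem 3.1, the state of (1.2) at $s=3/\lambda_r$ therefore approaches $\mathcal K$ as $\alpha\to0$.

The polynomial $\mathcal L$ vanishes on $\mathcal K$. By the Łojasiewicz gradient inequality [L63] and compactness, there are $q\in(0,1)$ and $C'$ such that $\mathcal L^{1-q}\le C'\|\nabla\mathcal L\|$ on a neighborhood of $\mathcal K$. None of these depends on $\alpha$. In that neighborhood,
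$$-\frac d{dt}\mathcal L^q\ge\frac q{C'}\|\nabla\mathcal L\| .$$
So from $s=3/\lambda_r$ until it leaves the neighborhood, the trajectory has length at most $C'\mathcal L^q/q$, evaluated at $s=3/\lambda_r$. This tends to $0$ with $\alpha$. For small $\alpha$ the trajectory therefore never leaves, and it converges. Its limit approaches $\mathcal K$ as $\alpha\to0$. ∎

### A.4. Proof of Theorem 4.1

Each component of the target will be compared with a $2\times2$ model.

**Lemma A.2.** *Let $B=e_2e_1^\top\in\mathbb R^{2\times2}$, and let $z$ solve $dz/ds=\mathcal P_z(B)/(N-2)$ with $z(0)=I$. The solution exists on an interval $[0,s_*)$ with $1\le s_*\le2$. As $s\uparrow s_*$,*
$$\sigma_1(z)\to\infty,\qquad\sigma_2(z)\to z_*\in(0,\infty),\qquad B_{11}\to1,\qquad B_{22}\to0,$$
*where entries are taken in the singular bases of $z$.*

*Proof.* With $\rho_i=1-\sigma_i(z)^{-(1-2/N)}$ we have $d\rho_i/ds=B_{ii}$. Also $|B_{11}|+|B_{22}|\le\|B\|_*=1$.

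The symmetric part of $B$ has eigenvalues $\pm1/2$. As in Lemma 5.5, $\sigma_1>\sigma_2$ for small $s>0$, and $B_{11}\to1/2$ as $s\downarrow0$. While $\sigma_1>\sigma_2$, the computation (A.1), with the constant matrix $B$ in place of $T$, gives
$$\frac{dB_{11}}{ds}\ge\frac{b_1^2}{(N-2)(1-\rho_1)}\ge0 .$$
Hence $B_{11}\ge1/2\ge|B_{22}|$. So $\rho_1-\rho_2$ is positive and nondecreasing, and the singular values never meet. Thus $\rho_1$ reaches $1$ at some $s_*\in[1,2]$, while $\rho_2$ has a finite limit below $1$.

Since $B$ has rank one and norm one,
$$b_1^2=\tfrac12\big(\|Bv_1\|^2+\|B^\top u_1\|^2\big)-B_{11}^2\ge B_{11}-B_{11}^2\ge\tfrac12(1-B_{11}).$$
Finally $1-\rho_1\le s_*-s$, so $\int^{s_*}ds/(1-\rho_1)=\infty$. Therefore $B_{11}\to1$, and so $B_{22}\to0$. ∎

*Proof of Theorem 4.1.* Fix $N$ and $\gamma$. It suffices to show that every sequence of instances satisfying the hypotheses with $\eta\to0$ has a subsequence along which the first bound eventually holds. The second bound then follows from (A.4), and the last assertion from the proof of Corollary 3.3.

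Since $r\le1/\gamma$, we may assume that $r$ is fixed and that $\lambda_i\to\ell_i$ for each $i$. The dimension $d$ may vary. Below, $o(1)$ and $O(\cdot)$ refer to this sequence, and matrices are measured in operator norm.

Put $s_0=0$ and $s_j=s_*/\ell_j$, so that $s_0<s_1<\dots<s_r$. Define square matrices of size $d-j$ by
$$Z_j(s)=z_*I_j\oplus\bigoplus_{j<i\le r}z(\ell_is)\oplus I_{d-2r},\qquad B_j=0_j\oplus\bigoplus_{j<i\le r}\ell_iB\oplus0_{d-2r}.$$

We prove by induction on $j=0,\dots,r$ that there are times $\tau_j$, with slow times tending to $s_j$, that have the following properties.

1. $\sigma_{j+1}=O(\alpha^N)$ on $[0,\tau_j]$.
2. If $j\ge1$, then at $\tau_j$ we have $\sigma_1>\dots>\sigma_{j+1}$, $\sigma_j/\alpha^N\to\infty$, and $\theta_i=o(1)$ for $i\le j$.
3. At $\tau_j$ there are orthonormal bases $L$ of $\operatorname{span}(u_{j+1},\dots,u_d)$ and $R$ of $\operatorname{span}(v_{j+1},\dots,v_d)$ with
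$$\alpha^{-N}L^\top WR=Z_j(s_j)+o(1),\qquad L^\top MR=B_j+o(1).$$

*The case $j=0$.* Take $\tau_0=0$. The $2r$ columns of $V$ and $O^\top U$ have Gram matrix $I+o(1)$, so in particular $d\ge2r$. Replace them by an orthonormal system at distance $o(1)$. List it in pairs, with each column of $V$ followed by the matching column of $O^\top U$. Complete it to a basis $R$, and put $L=OR$.

*The frames barely move.* Let $j<r$, and fix $s'\in(s_j,s_{j+1})$. Let $P_L$ and $P_R$ project onto the two moving spans in property 3. Transport the bases from $\tau_j$ by
$$\dot L=[\dot P_L,P_L]L,\qquad\dot R=[\dot P_R,P_R]R .$$
They remain orthonormal bases of those spans, and $L^\top\dot L=R^\top\dot R=0$. Put $Z=\alpha^{-N}L^\top WR$.

The singular values of $Z_j(s)$, for $s\le s'$, lie in a fixed interval $[2a,a']$ with $a>0$. Stop when $s=s'$ or when $\|Z-Z_j(s)\|=a$. Until then, $\sigma_{j+1}=O(\alpha^N)$ and $\int E_j\,dt=O(d\alpha^N)=o(1)$. By Lemma 5.3, the strict ordering persists, and
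$$\theta_i=o(1),\qquad\int\sigma_i^{1-2/N}b_i\,dt=o(1)\qquad(i\le j).$$
By Lemma 5.1(b), $\sigma_j$ increases whenever it is below $\lambda_j/2$. Hence $\sigma_{j+1}\le\sigma_j/2$ throughout, for all late terms of the sequence.

The only nonzero entries of $\dot P_L$ pair an index $i\le j$ with an index $l>j$. Their size is
$$\frac{K_{il}\,|\sigma_lT_{il}+\sigma_iT_{li}|}{\sigma_i^2-\sigma_l^2}\le2N\sigma_i^{1-2/N}\big(|T_{il}|+|T_{li}|\big).$$
By (A.2), $\int\|\dot P_L\|\,dt=o(1)$, and likewise for $P_R$. So $L$ and $R$ move by $o(1)$. For $j=0$ they are constant. By Lemma 2.2, both $L^\top TR$ and $L^\top GR$ equal $B_j+o(1)$, uniformly in time.

*The unlearned block follows the model.* The columns of $WR$ lie in the span of $L$, so $\dot L^\top WR=0$. Similarly, $L^\top W\dot R=0$. Thus (1.3) gives the exact equation
$$\frac{dZ}{ds}=\frac1{N-2}\,\mathcal P_Z(L^\top GR).$$
The matrix $Z_j$ solves the same equation with $B_j$ in place of $L^\top GR$.

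By the Cauchy integral formula, fractional powers are Lipschitz in operator norm on positive matrices with spectrum in a compact subset of $(0,\infty)$. The Lipschitz constant does not depend on the dimension. Grönwall's inequality therefore gives $Z=Z_j(s)+o(1)$ uniformly. In particular, the stop occurs at $s=s'$.

*The next component separates.* All these errors tend to zero for each fixed $s'$. By a diagonal argument, they still do if $s'\uparrow s_{j+1}$ slowly enough along the sequence. Let $\tau_{j+1}$ be the corresponding time.

By Lemma A.2, the largest singular value of $Z_j(s')$ tends to infinity. The other singular values of $Z_j(s)$ are bounded for $s<s_{j+1}$. This gives property 1 for $j+1$, together with $\sigma_{j+1}/\alpha^N\to\infty$ and $\sigma_{j+1}>\sigma_{j+2}$.

By Wedin's perturbation bound, the leading singular vectors of $Z$ and $Z_j(s')$ differ by $o(1/\|Z_j(s')\|)$. So their leading rank-one terms differ by $o(1)$, and so do the bounded remainders. Choose bases of the complements for $Z$ within $o(1)$ of those for $Z_j(s')$. Since $\sigma_2(z)\to z_*$ and $B_{22}\to0$, reordering these bases gives property 3 for $j+1$.

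Since $B_{11}\to1$, we have $T_{j+1,j+1}=\ell_{j+1}+o(1)$. Hence
$$D_{j+1}=D_j+\sigma_{j+1}(T)-T_{j+1,j+1}=o(1).$$
This completes property 2 and the induction.

*Conclusion.* Put $z_+=\max(1,z_*)$. At $\tau_r$ we have $\sigma_{r+1}\le(z_++o(1))\alpha^N$. Continue until $s=4/\lambda_r$ or $\sigma_{r+1}=2z_+\alpha^N$. Lemmas 5.3 and 5.1(b) give $\|T_{>r}\|=o(1)$. So $\rho_{r+1}$ grows by $o(1)$, and the second event does not occur.

Also $\rho_r(\tau_r)=1-o(1)$, and $d\rho_r/ds\ge\lambda_r/3$ while $\sigma_r\le\lambda_r/2$. Since $s_*\le2$, we have $\sigma_r\ge\lambda_r/2$ for $s\ge5/(2\lambda_r)$. By (A3), $E_r=o(\alpha^N)$. So (5.3) gives $\Psi_r=o(\alpha^N)$ on $[3/\lambda_r,4/\lambda_r]$. Lemma 5.4 with $\nu=1/2$ now gives $\|W-\widehat W_r\|_F\le Cz_+d\alpha^N$, and $z_+$ depends only on $N$. ∎

### A.5. Proof of Theorem 4.2

We use the scalar case of Yomdin's quantitative Sard theorem [Y83]; see also [YC04, Chapter 9].

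> Let $\varphi$ be a $C^k$ function on a ball in $\mathbb R^n$, with derivatives of orders $1,\dots,k$ bounded by $\Lambda$. For $0<x\le1$, the set $\{\varphi(\zeta):\|\nabla\varphi(\zeta)\|\le x\}$ is covered by at most $C'x^{-n/k}$ intervals of length $x$. Here $C'$ depends only on $n$, $k$, $\Lambda$ and the radius.

In this proof, $c$ and $C$ may depend on $N,r,\lambda,\beta$, but not on $d$, $\alpha$ or $c_1$. The constant $c_1$ is chosen last.

**Step 1: reduction to a length bound.** Take $\gamma=\lambda_r$ and $\eta=c_0\lambda_r$. Then (A2) holds for small $c_1$, and Lemmas 5.1 and 5.5 apply with $j=r$. Consider the maximal initial interval of positive times on which
$$s\le4/\lambda_r,\qquad\sigma_r>\sigma_{r+1},\qquad D_r\le4\eta,\qquad\rho_{r+1}\le1/2 .$$
On this interval,
$$\sigma_{r+1}\le8\alpha^N,\qquad\|T_{>r}\|\le6\eta,\qquad T_{ii}\ge\lambda_r-6\eta\ge0.9\lambda_r\quad(i\le r).\tag{A.5}$$
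In particular, $\rho_{r+1}\le24c_0<1/2$. By Lemma 5.1(d), the interval can end before $s=4/\lambda_r$ only if $D_r$ reaches $4\eta$. We shall prove that on the interval
$$\int\omega\,dt\le C\alpha^{-\beta}.\tag{A.6}$$
Then (5.1) gives $\theta_r\le\sqrt{3c_0}+Cc_1<2\sqrt{c_0}$. So $D_r<4\eta$, and the interval reaches $s=4/\lambda_r$.

Define $h\ge0$ by
$$h^2=-\frac d{dt}f(W)=\sum_{i,l}K_{il}G_{il}^2 .$$
The part of $\dot W$ in the first $r$ rows or columns has rank at most $2r$ and Frobenius norm at most $2\sqrt N\,h$. Hence $\omega\le Ch+E_r$. Since $\int E_r\,dt\le Cd\alpha^N\le C$, it suffices to bound $\int h\,dt$.

**Step 2: a function of $2r^2$ variables.** Let $\mathcal B$ be the ball of radius $5\sqrt r$ in $(\mathbb R^{d\times r})^2$, in the Frobenius norm. For $Y=(Y_1,Y_2)\in\mathcal B$, put $F(Y)=f(Y_1Y_2^\top)$. Since $\|\mathcal A(Z)\|_2\le2\|Z\|_*$, all derivatives of $F$ are bounded by $C$ on $\mathcal B$.

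By (1.5), $\|T(Y_1Y_2^\top)-M\|\le C\delta$ on $\mathcal B$. Let $\Pi_1(Y)$ and $\Pi_2(Y)$ project onto the $r$ leading left and right singular vectors of $T(Y_1Y_2^\top)$. By the contour integral formula for spectral projectors, they are within $C\delta$ of $UU^\top$ and $VV^\top$. Their derivatives of each fixed order are bounded by $C\delta$ in operator norm.

For $\zeta=(\zeta_1,\zeta_2)\in(\mathbb R^{r\times r})^2$ of norm less than $5\sqrt r$, consider the map
$$Y\longmapsto\big(\Pi_1(Y)U\zeta_1,\ \Pi_2(Y)V\zeta_2\big).\tag{A.7}$$
It maps $\mathcal B$ into its interior, with Lipschitz constant at most $1/2$. Let $Y(\zeta)$ be its fixed point, and put $\varphi(\zeta)=F(Y(\zeta))$. Differentiating the fixed point equation shows that the derivatives of $Y(\cdot)$ and $\varphi$, up to any fixed order, are bounded independently of $d$.

**Step 3: slow points have nearly critical values.** Let $\alpha^{N-2}\le x\le1$, and consider a time at which $h\le2x$. We claim that there is $\zeta$, of norm at most $4\sqrt r$, with
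$$\|\nabla\varphi(\zeta)\|\le Cx,\qquad|f(W)-\varphi(\zeta)|\le Cx .\tag{A.8}$$

Note that $d\alpha^N\le x$. For $i\le r$, we have $\sigma_i^{1-1/N}|T_{ii}-\sigma_i|\le2x$. By (A.5), either $\sigma_i\ge\lambda_r/2$ or $\sigma_i\le Cx$. Let $j$ count the indices of the first kind. Let $Y_1$ and $Y_2$ have the columns $\sqrt{\sigma_i}\,u_i$ and $\sqrt{\sigma_i}\,v_i$ for $i\le j$, padded with zero columns. Put $X=Y_1Y_2^\top$. Then $Y$ has norm at most $2\sqrt r$, and $\|W-X\|_*\le Cx$.

By (2.1), $K_{il}\ge c$ whenever $\min(i,l)\le j$. Therefore
$$\|G(X)v_i\|+\|G(X)^\top u_i\|\le Cx\qquad(i\le j),$$
and so $\|\nabla F(Y)\|\le Cx$.

Now $T(X)v_i=\sigma_iu_i+G(X)v_i$ and $\sigma_{r+1}(T(X))\le C\delta$. Writing $\Pi_1=\Pi_1(Y)$ and $\Pi_2=\Pi_2(Y)$, we get
$$\sigma_i\|(I-\Pi_1)u_i\|\le C\delta\|(I-\Pi_2)v_i\|+Cx .$$
The same inequality holds with left and right exchanged. Adding the two gives
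$$\|Y_1-\Pi_1Y_1\|_F+\|Y_2-\Pi_2Y_2\|_F\le Cx .$$

The matrices $\Pi_1U$ and $\Pi_2V$ have singular values at least $1/2$. So we can solve $\Pi_1U\zeta_1=\Pi_1Y_1$ and $\Pi_2V\zeta_2=\Pi_2Y_2$, with $\zeta$ of norm at most $4\sqrt r$. The map (A.7) then moves $Y$ by at most $Cx$. Hence $\|Y-Y(\zeta)\|_F\le Cx$. The derivative bounds of Step 2, together with $|f(W)-f(X)|\le Cx$, give (A.8).

**Step 4: the length.** Put $n=2r^2$, and fix an integer $k\ge nN/\beta$. Consider the times at which $x\le h\le2x$. By (A.8) and Yomdin's theorem, applied to $\varphi/C$, the values of $f(W)$ at these times lie in a set of measure at most $Cx^{1-n/k}$. Since $f(W)$ is monotone in $t$,
$$\int_{\{x\le h\le2x\}}h\,dt\le\frac1x\int_{\{x\le h\le2x\}}h^2\,dt\le Cx^{-n/k}.$$
Summing over $x=2^p\alpha^{N-2}\le1$, with $p=0,1,\dots$, gives at most $C\alpha^{-\beta}$.

The times with $h\ge1$ contribute at most $f(W(0))\le C$. The times with $h\le\alpha^{N-2}$ contribute at most $4/\lambda_r$, by (1.4). This proves (A.6).

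**Step 5: convergence.** The bounds (A.5) now hold up to $s=4/\lambda_r$. While $\sigma_r\le\lambda_r/2$, we have $d\rho_r/ds\ge0.4\lambda_r$. So $\sigma_r\ge\lambda_r/2$ for $s\ge5/(2\lambda_r)$.

From then on, $\|G-G_{>r}\|_F\le Ch$ by (2.1). Since $\widehat W_r=M$, Lemma 5.4 with $\nu=1/2$ gives
$$\|W-M\|_F\le C(h+d\alpha^N).$$
The matrix $W-M$ is within $8d\alpha^N$, in nuclear norm, of a matrix of rank at most $2r$. So RIP gives
$$\sqrt{f(W)}\le C\big(\|W-M\|_F+d\alpha^N\big),\qquad\|W-M\|_F\le C\big(\sqrt{f(W)}+d\alpha^N\big).$$
It follows that $\frac d{dt}f(W)=-h^2\le-cf(W)+C(d\alpha^N)^2$.

The slow times $5/(2\lambda_r)$ and $3/\lambda_r$ are at least $\alpha^{2-N}/(2N)$ apart in $t$. For small $c_1$ this exceeds $C\log(1/\alpha)$. Hence $f(W)\le C(d\alpha^N)^2$ for $s\in[3/\lambda_r,4/\lambda_r]$, and the theorem follows. ∎
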